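\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{lemdef}[theorem]{Lemma--Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}
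\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ord}{ord}

\title[Root numbers and ranks over imaginary quadratic fields]{Root numbers and ranks of quadratic twists over imaginary quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The root number of a quadratic twist of an elliptic curve is expected to determine its rank, outside a set of twists of density zero. We prove this over imaginary quadratic fields for a class of rational elliptic curves that are supersingular at $2$. The points come from a $2$-converse theorem for ring class twists, which allows $2$ to be split, inert or ramified, and which we deduce by congruences from the recently announced $2$-part of the Birch and Swinnerton-Dyer formula over $\Q$. As an application, we give an elliptic curve over $\Q(i)$ for which $100\%$ of the quadratic twists have rank exactly one.
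\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Root numbers are of interest mainly because they predict rational points. If an abelian variety $A$ over a number field $K$ has $W(A/K)=-1$, then the Birch and Swinnerton-Dyer conjecture requires $A(K)$ to be infinite. The formulae of Rohrlich \cite{Roh96} and Bisatt \cite{Bis19} make the sign easy to compute, but they do not produce the point. For the twists $E^\chi$ of an elliptic curve by the quadratic characters $\chi$ of $K$, ordered by the norm of the conductor, the expected answer is the following form of Goldfeld's conjecture.

\begin{conj}\label{conj}
$\rk E^\chi/K=\frac12\bigl(1-W(E^\chi/K)\bigr)$ for $100\%$ of $\chi$.
\end{conj}

When $K$ has no real place, the two signs need not be equally common. The extreme case is that of the \emph{lawful evil} curves of the Dokchitsers \cite{DD09}, all of whose quadratic twists have root number $-1$. Criteria for this phenomenon in any dimension are given in \cite[\S7]{Bis19}. In both papers the consequences for rational points depend on the parity conjecture.

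Our aim is to construct these points for almost all twists. Smith \cite{Smi22} has shown, over any number field and for generic $E$, that almost all twists have $2^\infty$-Selmer rank at most one. This settles the twists with root number $+1$. For the others one must pass from a Selmer class to a point, and over $\Q$ this has now been done.

\begin{theorem}[Smith \cite{Smi25}, OpenAI \cite{OAIa}]
Conjecture \ref{conj} holds for $K=\Q$.
\end{theorem}

We treat imaginary quadratic fields. Such a field $K$ has no Shimura curves of its own. However, $\Ind_{K/\Q}\chi$ is also induced from a quartic ring class character of a second imaginary quadratic field $F$, which varies with $\chi$. So for a curve defined over $\Q$ we may use Heegner points over $F$; the same dihedral relation underlies the work of Darmon, Rotger and Zhao over real quadratic fields \cite{DRZ12}. What is needed is a converse theorem for these characters. It has to be at the prime $2$, because of Smith's theorem, and it has to allow both $F$ and the character to be ramified at $2$. The converse theorems of \cite{OAIa,OAIb,BT26} concern elliptic curves over $\Q$, and so reach only quadratic ring class characters. For related equivariant main conjectures, see \cite{CS26}.

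Our proof propagates the primitivity of a Kolyvagin system along congruences, in the tradition of Greenberg--Vatsal \cite{GV00} and Kriz--Li \cite{KL19}. It uses the descent of Kolyvagin and Howard \cite{Kol91,How04} and Sweeting's ultraprimes \cite{Swe20}. Deformations at moving primes, determinants that are preserved when a local condition is switched, and the transfer of units all appear in \cite{OAIb}. The main new ingredient is the treatment of ramified characters at a supersingular prime (Lemma \ref{divide} and Proposition \ref{transfer}). It needs no signed local theory of the kind in \cite{Kob03}, because a nonzero Kolyvagin system determines its own local condition at $2$.

\subsection{Notation}\mbox{}\\

\noindent\begin{tabular}{l p{0.77\linewidth}}
$E,\ N,\ T$ & an elliptic curve over $\Q$, its conductor and its $2$-adic Tate module,\\
$a_q,\ c_v$ & traces of Frobenius and Tamagawa numbers,\\
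$\rk_2$ & the corank of the $2^\infty$-Selmer group,\\
$F,\ D,\ \tau$ & an imaginary quadratic field, its discriminant, and a complex conjugation,\\
$F[c]$ & the ring class field of conductor $c$,\\
$G_q$ & $=(\OO_F/q)^\times/(\Z/q)^\times$ for a prime $q\nmid 2D$, with generator $\sigma_q$,\\
$U,\ U_j$ & $U=U_0=(\OO_F\otimes\Z_2)^\times/\Z_2^\times$, and the image in $U$ of $1+2^j\OO_F\otimes\Z_2$,\\
$\PP$ & the set of bad primes of $E$ that ramify in $F$,\\
$\OO,\ \varpi$ & $\Z_2[\zeta]$ for a root of unity $\zeta$ of large $2$-power order, and a uniformiser,\\
$\Lambda,\ \bar\Lambda$ & $\OO[[X]]$ and $\Lambda/\varpi=\F_2[[X]]$.
\end{tabular}

\medskip
A prime $q\nmid 2ND$ is \emph{special} if it is inert in $F$ and $a_q$ is even, and \emph{neutral} otherwise.

\subsection{Statement of results}

\begin{theorem}\label{main}
Let $E/\Q$ be an elliptic curve without complex multiplication that has good supersingular reduction at $2$, and let $K$ be an imaginary quadratic field. Suppose that at each bad prime $p$, either
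\begin{enumerate}
\item $E$ has type $\mathrm I_n$ with $n$ odd, and $p$ is unramified in $K$; or
\item $E$ has type $\mathrm{III}$, $3<p\equiv3\bmod 8$, and $p$ is inert in $K$.
\end{enumerate}
Then Conjecture \ref{conj} holds for $E/K$, and $L(E^\chi/K,s)$ has a simple zero at $s=1$ for $100\%$ of the twists with root number $-1$. The density of twists of rank one and the average rank both equal
$$\frac12+\frac12\prod_{\p}\frac1{\Nm\p+1},$$
where $\p$ runs over the primes of $K$ of multiplicative reduction.
\end{theorem}

The theorem applies to every curve with squarefree discriminant that is supersingular at $2$, over every imaginary quadratic field of discriminant prime to $N$. When the product is empty the curve is lawful evil, and $100\%$ of its twists have rank one (Example \ref{evil}). In \S\ref{twists} we deduce Theorem \ref{main} from the following converse theorem.

\medskip
\noindent\textbf{Hypothesis A.} The curve $E/\Q$ has no complex multiplication and has good supersingular reduction at $2$. Some prime factor of $D$ does not divide $6N$. At each bad prime $p$, one of the following holds:
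\begin{enumerate}
\item $p$ splits in $F$;
\item $E$ has type $\mathrm I_n$ with $n$ odd;
\item $p$ is inert in $F$, and $E$ has type $\mathrm I_n^*$ with $n$ odd;
\item $p$ is inert in $F$, $3<p\equiv3\bmod8$, and $E$ has type $\mathrm{III}$ or $\mathrm{III}^*$.
\end{enumerate}

\begin{theorem}\label{converse}
Assume Hypothesis A. Let $\psi$ be a ring class character of $F$ of $2$-power order and conductor prime to $N$, with $\psi^2\neq1$ and $\psi^4$ unramified at $2$. Suppose that $W(E/F,\psi)=-1$ and that $H^1_f(F,T\otimes\psi)$ has rank one over $\OO$. Then $\psi$ occurs in $E(F^{\rm ab})\otimes\bar\Q_2$, and $L'(E/F,\psi,1)\neq0$.
\end{theorem}

\begin{remark}
We assume neither the parity conjecture nor finiteness of $\Sha$, but we do use the main theorem of the preprint \cite{OAIb}, stated as Fact \ref{bsd}. We do not prove that \emph{every} twist of a lawful evil curve has positive rank, since the method says nothing about twists with $\rk_2\geqslant3$. We also make no claim about central $L$-values of the twists with root number $+1$.
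\end{remark}

\section{Background on Selmer ranks and Heegner points}

\subsection{Selmer ranks}

\begin{fact}[{\cite[Theorems 1.1 and 2.14, Example 3.3]{Smi22}}]\label{smith}
Let $E/K$ be an elliptic curve over a number field with $\Gal(K(E[2])/K)\cong S_3$. Then $\rk_2E^\chi/K\leqslant1$ for $100\%$ of $\chi$, and $\exp(\rk E^\chi/K)$ has bounded average.
\end{fact}

Smith fixes the local components of $\chi$ at a finite set of places. Within each such class his height is proportional to the norm of the conductor.

\begin{fact}[\cite{DD11}]\label{parity}
Let $E/K$ be an elliptic curve over a number field and $L/K$ a quadratic extension. Then $(-1)^{\rk_2E/L}=W(E/L)$.
\end{fact}

\begin{fact}[{\cite[Theorem 1.1]{OAIb}}]\label{bsd}
Let $A/\Q$ be an elliptic curve with $\rk_2A/\Q\leqslant1$. Then its analytic and algebraic ranks equal $\rk_2A/\Q$, the group $\Sha(A/\Q)$ is finite, and the Birch and Swinnerton-Dyer formula holds up to a rational $2$-adic unit.
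\end{fact}

\subsection{Heegner points}
Until \S\ref{twists} we assume Hypothesis A. Inertia at $2$ acts on $E[2]$ through a group of order $3$, and the discriminant of $E$ is $5\bmod 8$. As $F$ ramifies at a prime not dividing $2N$, it follows that $\Gal(F(E[2])/F)\cong S_3$. In particular $E(F^{\rm ab})[2]=0$. Since $\OO_F^\times=\{\pm1\}$, we have $\Gal(F[2^kc]/F[1])=U/U_k\times\prod_{q|c}G_q$ for $c$ squarefree and prime to $2D$.

Fix a sign $\epsilon_p$ for each $p\in\PP$, and write $\p$ for the prime above $p$.

\begin{definition}
A ring class character $\psi$ of $2$-power order is \emph{admissible} if its conductor is prime to $N$, $\psi^4$ is trivial on $U$, and $\psi(\p)=\epsilon_p$ for all $p\in\PP$.
\end{definition}

The odd part of the conductor of such a character is squarefree and prime to $D$. Consider the multiplicative primes that are inert in $F$, together with the $p\in\PP$ for which $\epsilon_p=a_p$. An admissible $\psi$ has $W(E/F,\psi)=-1$ exactly when the number of these primes is even, and we assume that it is.

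In the quaternion algebra ramified at these primes, take an order of discriminant $N$ containing $\OO_F$, as in \cite[\S1.2]{CST14}. Let $Y$ be its Shimura curve; it has non-split Cartan level at the inert additive primes. Let $f_0:J_0(N)\to E$ have minimal degree, where $\deg f=f\circ f^\vee$. By Proposition \ref{degree} there is a nonzero $f:\Jac Y\to E$ with
\begin{equation}\label{deg}
\ord_2\deg f\leqslant\ord_2\deg f_0-\sum_{v\text{ inert}}\ord_2c_v(E/F).
\end{equation}
We map $Y$ to $\Jac Y\otimes\Q$ using the Hodge class. This introduces only odd denominators in $E$, because $q+1-T_q$ kills the Hodge class and $q+1-a_q$ is odd for some $q\nmid 2N$.

The CM points give $y(c)\in E(F[c])\otimes\Z_2$ for $c$ prime to $N$, with the following properties (see \cite[\S6]{CV07}, \cite[\S4]{Nek07} and \cite[\S1.2]{CST14}):
\begin{align}
\Tr_{F[qc]/F[c]}\,y(qc)&=\Bigl(a_q-\sum_{\Nm\q=q}\Frob_\q\Bigr)y(c)&&\text{for primes }q\nmid cN,\label{norm}\\
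\Tr_{F[4c]/F[2c]}\,y(4c)&=a_2y(2c)-y(c),\label{norm2}\\
y(\ell c)&\equiv\Frob_\ell y(c)&&\text{above every inert }\ell\nmid cN,\label{cong}\\
\Frob_\p y(c)&=\epsilon_py(c)&&\text{for }p\in\PP.\label{AL}
\end{align}
For admissible $\psi$ of conductor $c$, put $P_\psi=\sum_{g\in\Gal(F[c]/F)}\psi(g)\,g\,y(c)$.

\begin{fact}[{\cite{YZZ13}, \cite[Theorem 1.5]{CST14}}]\label{GZ}
Let $\phi$ be the newform of $E$ and $\hat h$ the N\'eron--Tate height over $F$. Then
$$L'(E/F,\psi,1)=2^{-|\PP|}\,\frac{8\pi^2(\phi,\phi)}{c\sqrt{|D|}}\cdot\frac{\hat h(P_\psi)}{\deg f}.$$
\end{fact}

\subsection{Dividing the points}
The points $P_\psi$ are divisible for local reasons, and we remove this divisibility before reducing modulo $\varpi$. We begin at $2$. Write $y_j=y(2^jc)$, where $c$ is odd.

\begin{lemma}\label{divide}
Let $\psi$ be admissible, and let $2^k$ be the $2$-part of its conductor. Then $\sum_{g\in U/U_k}\psi(g)gy_k=dz$, where $z$ is an $\OO$-linear combination of conjugates of $y_0,\dots,y_k$ depending only on $\psi|_U$, and one of the following holds.
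\begin{enumerate}
\item $d\in\{1,1+i\}$, and $z$ is congruent modulo $\varpi$ to a translate of $y_0$ under the decomposition group at $2$.
\item $d=2$, and $\psi|_U$ is one of the two quadratic characters with $k=3$ if $D$ is odd, or with $k=2$ if $4\,\|\,D$. When $4\,\|\,D$, the two resulting points $z$ differ by $y_0$ modulo $\varpi$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $2$-primary part of $U$ is $\langle\varepsilon\rangle\times U_2$, $\langle\varepsilon\rangle\times U_1$ or $U_0$, according as $D$ is odd, $4\,\|\,D$ or $8\mid D$. Here $\varepsilon$ has order two and the last factor is procyclic, say with generator $\sigma$. Recall that $a_2$ is even.

Suppose that $\psi(\sigma)=1$, or that $8\mid D$ and $\psi(\sigma)=-1$. Then $k\in\{0,2\}$ if $D$ is odd, and $k\leqslant1$ if $D$ is even. Take $d=1$. Modulo $\varpi$ the sum is a trace, and (1) follows from \eqref{norm} and \eqref{norm2}.

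Suppose that $\psi(\sigma)$ has order $4$, say $\psi(\sigma)=i$. Then $\sigma$ generates $U_{k-2}$, and by \eqref{norm2} the sum over $U_{k-2}/U_k$ is
$$(1+i\sigma)(1-\sigma^2)y_k=(1+i\sigma)(2y_k-a_2y_{k-1})+(1+i)y_{k-2}.$$
After division by $1+i$ this is congruent to $y_{k-2}$. The trace of $y_{k-2}$ is as in the first case.

Otherwise $\psi(\sigma)=-1$ and $8\nmid D$, so that $k$ is as in (2). The sum over $U_{k-2}/U_k$ is now
$$(1+\psi(\varepsilon)\varepsilon)(2y_k-a_2y_{k-1})+(1+\psi(\varepsilon))y_{k-2},$$
and dividing by $2$ gives (2).
\end{proof}

Next let $\psi$ be ramified at a special prime $q$, and put $\xi=\psi(\sigma_q)$. By \eqref{norm},
\begin{equation}\label{special}
\frac1{\xi-1}\sum_{j=0}^q\xi^j\sigma_q^j\,y(qc)=\sum_{j=0}^q\frac{\xi^j-1}{\xi-1}\sigma_q^j\,y(qc)+\frac{a_q}{\xi-1}y(c)\equiv D_qy(qc)+\frac{a_q}{\xi-1}y(c)\pmod\varpi,
\end{equation}
where $D_q=\sum_jj\sigma_q^j$ is Kolyvagin's derivative.

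Finally, the only relation among the ramified primes in the class group involves every odd prime factor of $D$. So the primes above $\PP$ are independent there, and they remain so together with the prime above $2$ when $D$ is even. By \eqref{AL}, summing over the group generated by the $\Frob_\p$ multiplies a point by $2^{|\PP|}$. We therefore set
$$d_\psi=2^{|\PP|}\,d\prod_q(\psi(\sigma_q)-1),$$
with $d$ as in Lemma \ref{divide} and the product over the special primes at which $\psi$ ramifies. These divisions take place at different primes, so they can be made simultaneously.

\subsection{Quadratic characters}

\begin{proposition}\label{anchor}
Let $\nu=1$, or let $\nu=\pm8$ and $8\nmid D$. There is an integer $m$, equal to $\nu$ times a product of odd primes split in $F$, with the following properties. The character $\psi_\nu$ of $F(\sqrt m)/F$ is admissible. The twist $A=E^m$ has $\rk A/F=1$ and finite $\Sha(A/F)$. The point $Q=P_{\psi_\nu}/d_{\psi_\nu}\in A(F)\otimes\Z_2$ is nonzero, and
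$$2\ord_2[A(F)\otimes\Z_2:\Z_2Q]\leqslant\ord_2|\Sha(A/F)|+\sum_{v\nmid2\text{ split}}\ord_2c_v(A/F).$$
\end{proposition}

\begin{proof}
Start with $m=\nu q_0$, where the prime $q_0\equiv1\bmod8$ splits in $F$, does not divide $N$, and gives the signs $\epsilon_p$. It exists because $D$ has a prime factor not dividing $2N$. By Fact \ref{parity} and the Cassels--Tate pairing, one of $\Sel_2(A/\Q)$ and $\Sel_2(A^D/\Q)$ has odd dimension and the other has even dimension. Both lie in $H^1(\Q,E[2])$.

Let $M=\Q(E[2],\mu_{8N|Dm|})$. Twisting by a prime $q$ that splits completely in $M$ lowers the dimension of either group by $2$ if its localisation at $q$ has rank $2$, and preserves the dimension if the rank is $1$ \cite[Proposition 3.3]{MR10}. The module $E[2]$ is absolutely irreducible. Moreover $H^1(M/\Q,E[2])=0$, since $\Gal(M/\Q)$ has a normal subgroup of order $3$ without invariants. So every homomorphism from the sum of the two Selmer groups to $E[2]$ is the localisation at some such $q$. We first lower the odd dimension to $1$. We then lower the even dimension to $0$, using primes at which the first group has nonzero localisation.

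Fact \ref{bsd} now applies to $A$ and $A^D$. The Birch and Swinnerton-Dyer quotient is invariant under isogeny and Weil restriction \cite{Mil72}, so up to a $2$-adic unit
$$L'(A/F,1)=\Omega_A|D|^{-1/2}\operatorname{Reg}(A/F)\,|\Sha(A/F)|\prod_vc_v(A/F).$$
Here $\Omega_A=\Omega_E(\Nm\mathfrak d_E/\Nm\mathfrak d_A)^{1/12}$, where $\mathfrak d$ denotes the minimal discriminant over $F$ and $\Omega_E=\int_{E(\mathbb C)}|\omega_E\wedge\bar\omega_E|$. The Manin constant is odd \cite{AU96}, so $8\pi^2(\phi,\phi)=\Omega_E\deg f_0$ up to a $2$-adic unit. Let $2^k$ be the $2$-part of the conductor of $\psi_\nu$, and put $b=\frac1{12}\ord_2\Nm\mathfrak d_A$. Fact \ref{GZ} gives
$$2\ord_2[A(F)\otimes\Z_2:\Z_2P_{\psi_\nu}]=|\PP|+k-b+\ord_2\Bigl(\frac{\deg f}{\deg f_0}\,|\Sha(A/F)|\prod_vc_v(A/F)\Bigr).$$
The odd inert places are absorbed by \eqref{deg}, and each place above $\PP$ has $\ord_2c_v=1$. It remains to show that $k-b+\sum_{v|2}\ord_2c_v$ is $0$ for $\nu=1$, which is clear, and $2$ for $\nu=\pm8$.

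Write $E$ over $\Z_2$ as $y^2+y=g(x)$. If $D$ is odd then $k=3$, and $A$ has the model $y^2=2u(4g(x/2)+1)$ with $u$ a unit. It has type II and discriminant of valuation $6$, so $b=1$ and $c_v=1$.

If $4\,\|\,D$ then $k=2$, and $F_v(\sqrt m)/F_v$ has conductor exponent $4$. So it is generated by a root of $z^2+z=\alpha$ with $v(\alpha)=-3$, and $A$ is $y^2+y=(1+4\alpha)g(x)+\alpha$. After one rescaling, Tate's algorithm gives type $\mathrm I_0^*$ with auxiliary cubic $x^3+1$ and discriminant of valuation $12$. Hence $b=1$ and $c_v=2$.
\end{proof}

\section{The Kolyvagin system}

We shall compare finitely many admissible characters. Fix $\OO$ containing their values, and let $\Sigma$ be the set of places of $F$ dividing $2N$ or one of their conductors. Let $\psi$ be one of these characters.

\subsection{An auxiliary variable}
Fix a non-principal ultrafilter on $\mathbb N$. Limits, and the phrase ``almost all $j$'', refer to it.

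\begin{lemma}\label{aux}
There are primes $q_j$ outside $\Sigma$, split in $F$ and with $a_{q_j}$ odd, and characters $\lambda_j:\Gal(F[q_j]/F)\to\Z/2^j$ with the following properties. The image of inertia at $q_j$ has bounded index. For $v\in\Sigma$, the limit of $\lambda_j(\Frob_v)$ in $\Z_2$ is nonzero if $v$ is odd and split, and zero otherwise.
\end{lemma}

\begin{proof}
Let $h$ be the class number of $F$. For an ideal $\mathfrak a$ write $\mathfrak a^h=(\alpha)$ and $\beta_{\mathfrak a}=\alpha/\bar\alpha$. Given a prime $\q_j$ above a split $q_j\equiv1\bmod2^j$, let $\lambda_j(\mathfrak a)$ be the $2^j$-th power residue symbol of $\beta_{\mathfrak a}$ at $\q_j$. The image of inertia has index at most $h$, and $\beta_v=\pm1$ for non-split $v$.

Take one $v$ from each pair of split places in $\Sigma$. The $\beta_v$ are multiplicatively independent, so their Kummer group over $F(\mu_{2^\infty})$ is open. Choose a square in this group whose coordinate at $v$ vanishes exactly when $v\mid2$. The Kummer field is a pro-$2$ extension of $F$, so this element lifts to one of order $3$ on $E[2]$. Choose the $\q_j$ with Frobenius elements converging to that lift.
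\end{proof}

Let $\Lambda_j=\Lambda/(2^j,(1+X)^{2^j}-1)$, and let $\TT_j=T\otimes\Lambda_j$ with $G_F$ acting on $\Lambda_j$ through $\Psi_j=\psi\cdot(1+X)^{\lambda_j}$. The group $\GG=G_F^{\mathbb N}$ acts on $\TT=T\otimes\Lambda$ through the limit of these actions. Write $\Psi:\GG\to\Lambda^\times$ for the limit of the $\Psi_j$. Since $a_{q_j}$ is odd, $\TT_j$ has no local cohomology above $q_j$.

\subsection{Selmer complexes}
An \emph{ultraprime} is a sequence $\ell=(\ell_j)$ of primes inert in $F$ such that $\ell_j+1$ and $a_{\ell_j}$ tend to $0$ in $\Z_2$. Sequences that agree for almost all $j$ are identified. A \emph{vertex} $n$ is a finite set of ultraprimes. We write $n\ell$ for $n\cup\{\ell\}$ and $n_j=\prod_{\ell\in n}\ell_j$.

The cohomology of $\TT_j$ with ramification allowed at $\Sigma$ and $q_jn_j$ is computed by a minimal complex of free $\Lambda_j$-modules. Its ranks are bounded in $j$, since the number of places is. Taking the limit of the matrices gives a finite free complex $\RG(n)$ over $\Lambda$. Modulo any open ideal, it agrees with the $j$-th complex for almost all $j$. In the same way we obtain local complexes $\RG_v$, localisation maps and local pairings. We treat the places above $2$ as a single place.

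Conjugation by $\tau$ replaces $\Psi$ by $\Psi^{-1}$. So the Weil pairing gives $\Lambda$-bilinear pairings $\langle x,x'\rangle_v=\operatorname{inv}_v(x\cup x'^\tau)$, whose sum vanishes on global classes. We refer to this as \emph{reciprocity}. Put $H_v=H^1(\RG_v)$, and define $L_v\subset H_v$ as follows.
\begin{enumerate}
\item For odd $v\in\Sigma$ we have $H^0=0$, and $H_v$ is a torsion module. Take $L_v=H_v$. If $v$ is split, then $H_v$ is the cokernel of $\Frob_v-1$ on $\TT^{I_v}$. Indeed, $\Frob_v-1$ is injective on $H^1(I_v,\TT)$ by Lemma \ref{aux}.
\item At $2$ only $H^1$ is nonzero, since $E[2]$ has no local invariants. By Lemma \ref{aux}, $H_2=H^1(F\otimes\Q_2,T\otimes\psi)\otimes_\OO\Lambda$, which is free of rank $4$. Take $L_2=H^1_f\otimes_\OO\Lambda$.
\item At an ultraprime $\ell$ the local action on $\TT$ is trivial. So $H_\ell=H_\ell^{\rm ur}\oplus H_\ell^{\rm tr}$, where the transverse part consists of the homomorphisms factoring through $G_{\ell_j}$. Both summands are isotropic and isomorphic to $\TT$. Take $L_\ell=H^{\rm tr}_\ell$ for $\ell\in n$, and $L_\ell=H_\ell^{\rm ur}$ otherwise.
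\end{enumerate}
Let $C_v\subset\tau_{\leqslant1}\RG_v$ be the subcomplex with the same $H^0$ and with $H^1=L_v$. Following \cite{Nek06}, put
$$C(n)=\operatorname{Cone}\Bigl(\RG(n)\oplus\bigoplus_{v\in\Sigma\cup n}C_v\to\bigoplus_{v\in\Sigma\cup n}\RG_v\Bigr)[-1].$$
This complex is perfect, since $\Lambda$ is regular. Adding an ultraprime with its unramified condition does not change it. All tensor products of complexes are derived.

\begin{lemma}\label{complex}
Let $k$ be the residue field at a prime of $\Lambda$ of height at most one. Then $C(n)\otimes k$ has cohomology only in degrees $1$ and $2$, of equal dimension. Its $H^1$ is the space $\Sel_n(k)$ of classes in $H^1(\RG(n)\otimes k)$ that lie locally in $L_v\otimes k$. These local conditions are isotropic.
\end{lemma}

\begin{proof}
The localisation of $\Lambda$ is a field or a discrete valuation ring, and each $L_v$ is a direct summand of $H_v$. So $C_v\otimes k\to\RG_v\otimes k$ is bijective on $H^0$ and injective on $H^1$. As $E(F)[2]=0$, this gives the claims in degrees $0$ and $1$, and $H^3$ vanishes by Poitou--Tate duality. The Euler characteristics of $\RG(n)$, $C_2$ and $\RG_2$ are $-2$, $-2$ and $-4$, and the others are zero. The pairings vanish on the $L_v$ over $\Lambda$, and hence over $k$.
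\end{proof}

Call the ultraprimes and the place $2$ \emph{movable}. At such a place $H_v$ is free of rank $4$, its pairing is perfect, and $L_v$ is an isotropic summand of rank $2$.

After reduction modulo $\varpi$ the same holds at each special $q\in\Sigma$, and we then call these places movable too. Indeed, the local action on $\TT/\varpi$ is trivial. If $\psi$ is unramified at $q$, then $L_q/\varpi$ is the unramified summand. If $\xi=\psi(\sigma_q)\ne1$, then $L_q$ consists of the cocycles $g\mapsto(g-1)t/(\xi-1)$ with $t\in\TT$. Such a cocycle takes the value $t$ on $\sigma_q$, so $L_q/\varpi$ is a complement to the unramified summand.

\subsection{Choosing ultraprimes}
Let $k$ be as in Lemma \ref{complex}, and let $\Psi_k$ be the image of $\Psi$ in $k^\times$. If $\Psi_k^2=1$, then $k$ has characteristic zero and $\tau$ acts on $\Sel_n(k)$.

\begin{lemma}\label{cheb}
Let $S$ be a subspace of $H^1(\RG(n)\otimes k)$.
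\begin{enumerate}
\item If $\Psi_k^2\neq1$ and $\dim S\leqslant2$, then $\loc_\ell$ is injective on $S$ for some $\ell\notin n$.
\item If $\Psi_k^2=1$, $S$ is $\tau$-stable and $0\neq x\in S$, then for some $\ell\notin n$ the map $\loc_\ell$ is nonzero on $x$ and on each nonzero eigenspace of $\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $V=\TT\otimes k$, which is absolutely irreducible. Evaluating $j$-th cochains at $g_j$ and taking the limit gives a map $S\to H^1(\GG,V)$. It is injective. Indeed, after clearing denominators, a cocycle with limit $g\mapsto(g-1)t$ agrees with this coboundary modulo each open ideal for almost all $j$, since otherwise we could choose elements $g_j$ at which it does not.

Let $\GG_0$ be the kernel of $\GG\to\mathrm{GL}(T)\times\Lambda^\times$. By Lemma \ref{aux} the image contains an open subgroup of $1\times(1+X)^{\Z_2}$, and by Serre's theorem it contains an open subgroup of $\mathrm{GL}(T)\times1$. So some central element acts on $V$ by a scalar other than $1$, and $H^1(\GG/\GG_0,V)=0$. It follows that the evaluations at elements of $\GG_0$ span $\Hom(S,V)$.

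For $g\in\GG_0$, Chebotarev's theorem gives an ultraprime $\ell$ whose Frobenius elements approximate $\tau g_j$. Then $\loc_\ell(s)=s(g)+s(\tau g\tau)\in V=H^{\rm ur}_\ell\otimes k$. These maps form an additive subgroup $Z$ of $\Hom(S,V)$.

In case (1), $V$ is not isomorphic to its conjugate $T\otimes\Psi_k^{-1}$. So the pairs of evaluations at $g$ and $\tau g\tau$ span $\Hom(S,V)^2$, and $Z$ spans $\Hom(S,V)$. A quadratic form that vanishes on an additive group also vanishes on its span. Applying this to the determinant proves (1).

In case (2), $Z$ spans the $\tau$-equivariant maps. It is Zariski dense in that space, because $k$ has characteristic zero. This proves (2).
\end{proof}

\subsection{Derivative classes}
Let $c$ be the conductor of $\psi$. Let $\Delta\subset\Gal(F[cq_jn_j]/F)$ be generated by the inertia groups at $c$ and the $\Frob_\p$ for $p\in\PP$. Let $S_j$ be a set of coset representatives for $\Delta\times\prod_{\ell\in n}G_{\ell_j}$, and consider
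\begin{equation}\label{class}
\sum_{s\in S_j}\Psi_j(s)\,s\prod_{\ell\in n}D_{\ell_j}\cdot\frac1{d_\psi}\sum_{g\in\Delta}\psi(g)\,g\,y(cq_jn_j)\ \in\ E(F[cq_jn_j])\otimes\Lambda_j.
\end{equation}
We have $(\sigma_{\ell_j}-1)D_{\ell_j}=\ell_j+1-\Tr$. So modulo any open ideal and for almost all $j$, the element \eqref{class} is Galois invariant and independent of $S_j$. Its Kummer class descends uniquely to $F$, since $E(F^{\rm ab})[2]=0$. Let $\kappa_n\in H^1(\RG(n))$ be the limit of these classes.

\begin{lemma}\label{KS}
We have $\kappa_n\in H^1(C(n))$. For $\ell\notin n$ we have $\loc_\ell\kappa_{n\ell}=\varphi_\ell(\loc_\ell\kappa_n)$, where $\varphi_\ell:H_\ell^{\rm ur}\to H_\ell^{\rm tr}$ is an isomorphism.
\end{lemma}

\begin{proof}
The curve $E$ has good reduction at $2$, and $F[cq_jn_j]/F[c]$ is unramified there. So $\kappa_n$ satisfies the Kummer condition over $F[c]$, and hence lies in the saturated submodule $L_2$. For $\ell\in n$, the operator $D_{\ell_j}$ acts on reductions above $\ell_j$ as $\ell_j(\ell_j+1)/2$, which tends to $0$. So $\kappa_n$ is transverse at $\ell$.

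The last claim is Kolyvagin's calculation (cf.\ \cite[\S6]{Gro91}), which we recall because the prime is $2$. Let $q$ be inert, with $2^e$ dividing $q+1$ and $a_q$. Let $y$ and $y'$ be corresponding combinations of Heegner points without and with $q$ in the conductor, and let $\bar y$ be the reduction of $y$. By \eqref{norm} and \eqref{cong}, the descended class of $D_qy'$ modulo $2^e$ takes the value
$$\Bigl(\frac{a_q}{2^e}-\frac{q+1}{2^e}\Frob_q\Bigr)\bar y$$
on $\sigma_q$. The Kummer class of $y$ takes the value $\bigl(\frac{a_q}{2^e}\Frob_q-\frac{q+1}{2^e}\bigr)\bar y$ on $\Frob_q^2$. The first value is obtained from the second by applying the automorphism $\Frob_q$ of $E[2^e]$. This holds for every $e\geqslant1$.
\end{proof}

\section{The index}

Let $R$ be $\Lambda$, $\Lambda/\varpi$ or $\Lambda/X$, with fraction field $k$. Let $C$ be a Selmer complex over $R$ as above. For movable $v$, let $C^v$ be obtained by replacing $L_v$ by $H_v$. There is an exact sequence
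\begin{equation}\label{relax}
0\to H^1(C)\to H^1(C^v)\to H_v/L_v\xrightarrow{\partial_v}H^2(C)\to H^2(C^v)\to0.
\end{equation}
We write $C_k=C\otimes k$, and view $\det^{-1}C$ as an $R$-lattice in $\det H^1(C_k)\otimes\det H^2(C_k)^{-1}$. The \emph{index} of a nonzero element of this line is its ratio to a generator of the lattice, taken in $k^\times/R^\times$.

\begin{lemdef}\label{theta}
Suppose that $H^1(C_k)$ has dimension one and is spanned by $\kappa$.
\begin{enumerate}
\item If $v$ is movable and $\loc_v\kappa\neq0$, then $H^2(C_k^v)=0$, and $H^1(C^v_k)$ has dimension $2$ and injects into $H_v\otimes k$.
\item There is a unique isomorphism $\theta:H^2(C_k)\to k$ with $\theta\circ\partial_v=\langle\kappa,\cdot\,\rangle_v$ for all movable $v$.
\end{enumerate}
We define $\ind(C,\kappa)$ to be the index of $\kappa\otimes\theta$.
\end{lemdef}

\begin{proof}
In (1), injectivity is clear. The image is isotropic by reciprocity, so it has dimension at most $2$. By \eqref{relax} we also have $\dim H^1(C_k^v)-\dim H^2(C^v_k)=2$, and (1) follows. This argument is valid for every field $k$ in Lemma \ref{complex}.

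Such a $v$ exists by Lemma \ref{cheb}. Then $\partial_v$ is onto and $\langle\kappa,\cdot\,\rangle_v$ vanishes on its kernel, which defines $\theta$. If $w$ is another movable place and $\partial_vx+\partial_wx'=0$, then $(x,x')$ comes from a global class. Reciprocity now gives the formula at $w$.
\end{proof}

Note that $\ind(C,a\kappa)=a^2\ind(C,\kappa)$. If $R$ is a discrete valuation ring and a change of local conditions $C'\to C$ has cone $M[-1]$, with $M$ of finite length, then
\begin{equation}\label{length}
\ord\ind(C',\kappa)=\ord\ind(C,\kappa)-\operatorname{length}M.
\end{equation}

\begin{lemma}\label{switch}
Let $C$ and $C'$ differ only at a movable place $v$, where their conditions $L$ and $L'$ are complementary. Suppose that $H^1(C_k)=k\kappa$ with $\loc_v\kappa\neq0$. Let $\kappa'\in H^1(C'_k)$ satisfy $\loc_v\kappa'=\varphi(\loc_v\kappa)$ for an $R$-isomorphism $\varphi:L\to L'$. Then $H^1(C'_k)=k\kappa'$, and both $\ind(C,\kappa)$ and $\ind(C',\kappa')$ equal the index of $\kappa\wedge\kappa'$ in $\det^{-1}C^v$.
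\end{lemma}

\begin{proof}
By Lemma \ref{theta}, $\kappa$ and $\kappa'$ form a basis of $H^1(C^v_k)$, and so $H^1(C'_k)=k\kappa'$. Choose $x\in L'\otimes k$ with $\langle\kappa,x\rangle_v=1$. The isomorphism $\det^{-1}C^v\cong\det^{-1}C\otimes\det L'$ given by \eqref{relax} sends $\kappa\wedge\kappa'$ to $\pm(\kappa\otimes\theta)\otimes(\loc_v\kappa'\wedge x)$.

Fix a basis of $\det L'$, and consider the linear forms $\langle\kappa,\cdot\,\rangle_v$ and $\loc_v\kappa'\wedge\cdot$ on $L'\otimes k$. They are proportional, since both kill $\loc_v\kappa'$. Each is the image of $\loc_v\kappa$ under an $R$-isomorphism $L\to\Hom(L',R)$. As $R$ is factorial, they have the same content, and so their ratio is a unit. Hence $\loc_v\kappa'\wedge x$ generates $\det L'$. This proves the claim for $C$, and the claim for $C'$ follows by symmetry.
\end{proof}

\begin{definition}
A vertex $n$ is \emph{simple} over $R$ if $\Sel_n(k)$ has dimension one and is spanned by $\kappa_n$. The system $(\kappa_n)$ is \emph{primitive} over $R$ if $\ind(C(n)\otimes R,\kappa_n)=1$ for some simple vertex $n$.
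\end{definition}

By Lemmas \ref{KS} and \ref{switch}, if $n$ is simple and $\loc_\ell\kappa_n\neq0$ with $\ell\notin n$, then $n\ell$ is simple and has the same index.

\begin{proposition}\label{integral}
The index of a simple vertex over $\Lambda$ lies in $\Lambda$. Moreover, primitivity over $\Lambda$, over $\Lambda/\varpi$ and over $\Lambda/X$ are equivalent.
\end{proposition}

\begin{proof}
Let $P$ be a prime of height one, and let $k$ now denote its residue field.

First suppose that $\kappa_n\neq0$ and $\dim\Sel_n(k)=1$. Then $n$ is simple over $\Lambda$, by semicontinuity. Choose $\ell$ with $\loc_\ell$ nonzero on $\Sel_n(k)$. By Lemma \ref{theta}(1), the localisation $C(n)^\ell_P$ is a free module of rank $2$ in degree $1$, and $\loc_\ell$ is injective on it. It contains $\kappa_n$ and $\kappa_{n\ell}$, so by Lemma \ref{switch} the index of $n$ lies in $\Lambda_P$. The index is a unit of $\Lambda_P$ exactly when these two classes are independent modulo $P$, that is, when $\kappa_n$ is nonzero in $\Sel_n(k)$. In that case, for $P=(\varpi)$ or $(X)$, it reduces to the index over $\Lambda/P$, since both are the index of $\kappa_n\wedge\kappa_{n\ell}$.

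Now let $n$ be any simple vertex over $\Lambda$. We claim that some simple vertex $n'$ with the same index has $\dim\Sel_{n'}(k)=1$. Put $S=\Sel_n(k)$, and suppose that $\dim S\geqslant2$. Let $x\in S$ be the reduction of a generator of the free module $H^1(C(n))_P$. It is nonzero, and any $\ell$ with $\loc_\ell x\neq0$ gives a simple vertex $n\ell$ with the same index.

Suppose that $\ell$ can also be chosen so that $S$ maps onto $H_\ell^{\rm ur}\otimes k$. By reciprocity $\Sel_{n\ell}(k)$ is then the kernel of this map, and the dimension drops by $2$. Lemma \ref{cheb} provides such an $\ell$, unless $\Psi_k^2=1$ and $\tau$ acts on $S$ by a sign $\epsilon$. In that case take any $\ell$ from Lemma \ref{cheb}(2). The image of $S$ is the $\epsilon$-eigenline of $H_\ell^{\rm ur}\otimes k$. By reciprocity, the image of $\Sel_{n\ell}(k)$ lies in the $(-\epsilon)$-eigenline of $H_\ell^{\rm tr}\otimes k$. The two maps have the same nonzero kernel. So either the dimension drops, or it is unchanged and both signs now occur. The claim follows by induction.

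Thus the index of a simple vertex lies in every $\Lambda_P$, and hence in $\Lambda$. The equivalences follow, because an element of $\Lambda$ is a unit if and only if it is a unit modulo $\varpi$, or modulo $X$.
\end{proof}

\begin{lemma}\label{exchange}
Let $k$ be the fraction field of $R$. Suppose that $\Psi_k^2\ne1$, that $\kappa_n\neq0$ in $\Sel_n(k)$, and that $v$ is movable. Then for some $\ell\notin n\cup\{v\}$ we have
$$\loc_\ell\kappa_n\neq0\quad\text{and}\quad\loc_v\kappa_{n\ell}\notin k\cdot\loc_v\kappa_n.$$
In particular, the localisations at $2$ of a nonzero system span $L_2\otimes k$.
\end{lemma}

\begin{proof}
By \eqref{relax} there is a class $z\in H^1(C(n)^v_k)$ independent of $\kappa_n$. Choose $\ell$ so that $\loc_\ell\kappa_n$ and $\loc_\ell z$ form a basis of $H_\ell^{\rm ur}\otimes k$. The transverse class $\loc_\ell\kappa_{n\ell}$ is nonzero, and it is orthogonal to $\loc_\ell\kappa_n$ by reciprocity. So $\langle\kappa_{n\ell},z\rangle_\ell\neq0$. Reciprocity now gives $\langle\kappa_{n\ell},z\rangle_v\neq0$, whereas $\langle\kappa_n,z\rangle_v=0$. For the last assertion, apply this twice.
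\end{proof}

\section{The converse theorem}

Let $\psi$ be as in Theorem \ref{converse}, and take $\epsilon_p=\psi(\p)$. We first choose the characters to be compared.

\begin{lemma}\label{chars}
Let $s$ be a set of special primes at which $\psi$ ramifies. There is an admissible character $\psi^s$ that agrees with $\psi$ on the decomposition groups at $2$ and on $G_q$ for $q\in s$, and is unramified at all other special primes.
\end{lemma}

\begin{proof}
Let $c=2^kc'$ be the conductor of $\psi$, with $c'$ odd. We have prescribed a character of
$$\Pi=\bigl((F\otimes\Q_2)^\times/\Q_2^\times\bigr)/U_k\times\prod_{q|c'}G_q\times\prod_{p\in\PP}\langle\Frob_\p\rangle,$$
taking it trivial on $G_q$ for $q\notin s$. If $2$ is not split, then $\Pi$ injects into $\Gal(F[c]/F)$ and the character extends.

If $2$ is split, the kernel is infinite cyclic. It is generated by the image of some $\beta\in F^\times$ with $\beta/\bar\beta$ of infinite order. By Kummer theory there is a split prime $q'\nmid cN$ such that the order of $\beta$ in $G_{q'}$ is divisible by the order of $\psi$. The character then extends to $\Gal(F[cq']/F)$. In both cases we take the $2$-primary part of an extension.
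\end{proof}

We take $\psi^s=\psi$ when $s$ is the full set. Choose $\OO$, $\Sigma$ and the $\lambda_j$ once for all the $\psi^s$ and all the $\psi_\nu$ of Proposition \ref{anchor}. Call a character \emph{primitive} if its system is.

\begin{lemma}\label{base}
Each $\psi_\nu$ is primitive.
\end{lemma}

\begin{proof}
We work modulo $X$ at the vertex $\emptyset$, where everything is defined over $\Z_2$. By \eqref{norm}, and since $a_{q_j}$ is odd, $\kappa_\emptyset$ is a unit times the Kummer class of $Q$. So this vertex is simple.

Let $C_f$ be the Selmer complex of $T_2A$ with the Kummer condition at every place. By Poitou--Tate duality, $H^1(C_f)=A(F)\otimes\Z_2$, and $H^2(C_f)$ is the Pontryagin dual of the $2^\infty$-Selmer group. The maps $\partial_v$ are given by the local Tate pairings. Thus $H^2(C_f)$ is an extension of $\Hom(A(F),\Z_2)$ by a group of order $|\Sha(A/F)[2^\infty]|$, and $\theta$ is evaluation at $Q^\tau=\pm Q$. Hence
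$$\ord_2\ind(C_f,Q)=2\ord_2[A(F)\otimes\Z_2:\Z_2Q]-\ord_2|\Sha(A/F)|.$$
The complex $C(\emptyset)/X$ differs from $C_f$ only at the odd split places. There it has the unramified condition, whose index in the Kummer condition is the $2$-part of $c_v(A/F)$. By \eqref{length} and Proposition \ref{anchor}, the index of $\emptyset$ modulo $X$ has valuation at most $0$. By Proposition \ref{integral} and its proof, it is the reduction of an element of $\Lambda$. So it is a unit.
\end{proof}

\begin{proposition}\label{transfer}
The character $\psi$ is primitive.
\end{proposition}

\begin{proof}
We work over $\bar\Lambda$, with fraction field $k$. All our characters give the same module $\TT/\varpi$, and $\Psi_k^2\neq1$. They also give the same local conditions at the bad places.

\emph{Neutral primes.} Let $q\in\Sigma$ be neutral, and suppose that the character is unramified at $q$. Inserting $q$ into the conductor in \eqref{class} multiplies the reduced system by an element $e_q$, given by \eqref{norm}. If $q$ is inert, then $e_q=1$ and there is no local cohomology. If $q=v\bar v$ is split, then $e_q=a_q+\Psi(\Frob_v)+\Psi(\Frob_v)^{-1}$, which is nonzero by Lemma \ref{aux}. Up to a unit it is the determinant of $\Frob-1$ on $\TT/\varpi$ at each of $v$ and $\bar v$. By \eqref{length}, multiplying the system by $e_q$ and replacing $L_v$ and $L_{\bar v}$ by $0$ changes no index. For a character ramified at $q$, these modules are already $0$.

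We make this change at every neutral prime in $\Sigma$ for every character, and write $\bar\kappa(\cdot)$ for the resulting systems. Each of them depends only on the restrictions of the character to $U$ and to the special $G_q$. Their complexes differ only at $2$ and at the special primes. The condition at $2$ is the extension of scalars of a plane $L(\cdot)$ in the $\F_2$-space $H^1(F\otimes\Q_2,E[2])$.

\emph{The prime $2$.} We show that $\psi^\emptyset$ is primitive. The character $\psi_1$ is in case (1) of Lemma \ref{divide}. If $D$ is odd, then $\psi_8$ and $\psi_{-8}$ give both restrictions in case (2). If $4\,\|\,D$, then $\psi_8$ gives one of them. The decomposition groups at $2$ act trivially on $\bar\Lambda$. So Lemma \ref{divide} leaves two possibilities:
$$\bar\kappa(\psi^\emptyset)=\bar\kappa(\psi_\nu)\ \text{ for some }\nu,\qquad\text{or}\qquad4\,\|\,D\ \text{ and }\ \bar\kappa(\psi^\emptyset)=\bar\kappa(\psi_1)+\bar\kappa(\psi_8).$$
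In the first case, the localisations of the common system span $L(\psi_\nu)\otimes k$, by Lemmas \ref{base} and \ref{exchange}. So $L(\psi^\emptyset)=L(\psi_\nu)$, the two complexes agree, and $\psi^\emptyset$ is primitive.

In the second case put $L=L(\psi_1)$ and $L'=L(\psi_8)$. We claim that $L\cap L'=0$. Let $F'/F_v$ be the ramified quadratic extension cut out by $\psi_8$ at $v\mid2$, with maximal ideals $\mathfrak m'$ and $\mathfrak m$. The intersection is the image of the norms from $E(F')$ in $E(F_v)/2$ \cite[Lemma 2.9]{MR10}, and the latter group has order $4$.

The reduction of $E$ has odd order, so we may work in the formal group of the model $y^2+y=g(x)$. The formal norm of $x\in\mathfrak m'$ is a power series in $\Tr x$ and $\Nm x$. Its linear part is $\Tr x$, and the coefficient of $(\Nm x)^2$ is odd because the height is two. The different of $F'/F_v$ is $\mathfrak m'^4$, so $\Tr\mathfrak m'=\mathfrak m^2$ and $\Tr\mathfrak m'^2=\mathfrak m^3$. The formal norm is therefore $\Tr x+(\Nm x)^2$ modulo $\mathfrak m^3$. For a uniformiser $x$ both terms have valuation $2$, and they cancel because the residue field is $\F_2$. Hence all norms lie in $\hat E(\mathfrak m^3)$, which has index $4$. This proves the claim.

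By Lemma \ref{exchange}, the plane $L(\psi^\emptyset)\subset L\oplus L'$ projects onto both summands. So it is the graph of an isomorphism $\varphi:L\to L'$. It is therefore complementary to $L$, and
$$\loc_2\bar\kappa_n(\psi^\emptyset)=(1+\varphi)\loc_2\bar\kappa_n(\psi_1)\quad\text{for all }n.$$
Take a simple vertex of index $1$ for $\psi_1$. By Lemma \ref{exchange} we may assume that its class is nonzero at $2$. Lemma \ref{switch} now shows that $\psi^\emptyset$ is primitive.

\emph{Special primes.} Suppose that $\psi^s$ is primitive, and let $s'=s\cup\{q\}$. The complexes of $\psi^s$ and $\psi^{s'}$ differ only at $q$, where the first has the unramified condition and the second has a complement to it. By \eqref{special}, $\bar\kappa_n(\psi^{s'})$ is the derivative class at $q$ plus a multiple of $\bar\kappa_n(\psi^s)$. So the calculation in Lemma \ref{KS}, with $e=1$, shows that the two localisations at $q$ correspond under an isomorphism of the local conditions. By Lemma \ref{exchange}, $\psi^s$ has a simple vertex of index $1$ whose class is nonzero at $q$. Lemma \ref{switch} shows that $\psi^{s'}$ is primitive, and we conclude by induction.
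\end{proof}

\begin{proof}[Proof of Theorem \ref{converse}]
Let $k$ be the fraction field of $\Lambda/X$. Then $\Psi_k^2=\psi^2\neq1$, and $\Sel_\emptyset(k)$ is the Bloch--Kato Selmer group, which has dimension one. By Propositions \ref{transfer} and \ref{integral}, some $\kappa_n$ is nonzero over $k$. Call such a vertex \emph{minimal} if $|n|$ is as small as possible. For minimal $n$, Lemma \ref{KS} gives $\loc_\ell\kappa_n=0$ for all $\ell\in n$. Hence $\kappa_n$ spans $\Sel_\emptyset(k)$.

Suppose that a minimal vertex $n$ contains an ultraprime $v$. By Lemma \ref{exchange} there is an $\ell$ with $\loc_\ell\kappa_n\neq0$ and $\loc_v\kappa_{n\ell}\neq0$. Put $n'=n\ell\setminus\{v\}$. Then $\kappa_{n'}\neq0$ by Lemma \ref{KS}, so $n'$ is also minimal. Thus $\kappa_{n'}$ spans $\Sel_\emptyset(k)$ and vanishes at $\ell$. This contradicts $\loc_\ell\kappa_n\neq0$.

Therefore $\kappa_\emptyset\neq0$. This class is a multiple of the Kummer class of $P_\psi$, so $P_\psi\neq0$. Fact \ref{GZ} gives $L'(E/F,\psi,1)\neq0$.
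\end{proof}

\section{Almost all quadratic twists}\label{twists}

\begin{proof}[Proof of Theorem \ref{main}]
The discriminant of $E$ has odd valuation at each bad prime, and $K$ is unramified at these primes. So $\Gal(K(E[2])/K)\cong S_3$, and Fact \ref{smith} applies. Applying Fact \ref{parity} to $K/\Q$ and to the extension cut out by $\chi$ gives $(-1)^{\rk_2E^\chi/K}=W(E^\chi/K)$. For the first two assertions it therefore suffices to treat almost all $\chi$ with $\rk_2E^\chi/K=1$.

Let $\chi$ cut out $K(\sqrt\delta)$, and put $\rho=\Ind_{K/\Q}\chi$. The image of $\rho$ lies in the dihedral group of order $8$ in $\mathrm O_2(\mathbb R)$. Its determinant cuts out $F=\Q(\sqrt{D_K\Nm\delta})$, where $D_K$ is the discriminant of $K$, and this field is imaginary. The group $G_F$ acts by rotations. So $\rho=\Ind_{F/\Q}\psi$ with $\psi^4=1$, and comparing determinants shows that $\psi$ is a ring class character.

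We discard those $\chi$ for which every prime factor of $D$ divides $6ND_K$. The norm of the conductor of such a $\chi$ is a square up to a bounded factor, so they have density zero. For the remaining $\chi$ we have $F\neq K$. Then $\rho$ is irreducible, and $\psi^2\neq1$.

Let $p$ be a bad prime. If $\chi$ is ramified at every place above $p$, we twist both $E$ and $\chi$ by the quadratic Dirichlet character of conductor $p$. This leaves $E^\chi$ and $F$ unchanged, and $E$ is still supersingular at $2$. It makes $\rho$ unramified at $p$, and changes the type at $p$ to $\mathrm I_n^*$ or $\mathrm{III}^*$. If $p$ splits in $K$ and $\chi$ is ramified at just one place above it, then inertia acts through a reflection. In that case $F$ is ramified at $p$, the character $\psi$ is not, and the type is $\mathrm I_n$. Otherwise $\rho$ is already unramified at $p$.

After these twists Hypothesis A holds, and the conductor of $\psi$ is prime to $N$. By Shapiro's lemma, the $L$-function, the Selmer rank and the rank of $E^\chi/K$ are those of $E/F$ twisted by $\psi$. Theorem \ref{converse} now shows that $E^\chi/K$ has rank one and that its $L$-function has a simple zero.

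It remains to count signs. Put $\omega_v=W(E^\chi/K_v)\chi_v(-1)$, so that $W(E^\chi/K)=\prod_v\omega_v$. Then $\omega_v=-1$ at the complex place, and $\omega_v=1$ at the places where $E$ has good reduction. At a place of type III the residue field has square order, so $\omega_v=1$ by \cite[Theorem 2]{Roh96}. At a multiplicative place $\p$, the same theorem shows that $\omega_\p=-1$ exactly when $E^\chi$ has split multiplicative reduction.

The local components of $\chi$ are independent, and each has probability inversely proportional to the norm of its conductor \cite{Woo10}. So $\omega_\p=-1$ with probability $\Nm\p/(2\Nm\p+2)$, and the mean of $\omega_\p$ is $1/(\Nm\p+1)$. This gives the stated density. By the moment bound in Fact \ref{smith}, the exceptional twists do not affect the average rank.
\end{proof}

\begin{example}
The curve $X_0(11)$ has $a_2=-2$ and type $\mathrm I_5$ at $11$. So Conjecture \ref{conj} holds for it over every imaginary quadratic field in which $11$ is unramified. Over $\Q(i)$, its quadratic twists have rank one with density $123/244$ and rank zero with density $121/244$.
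\end{example}

\begin{example}\label{evil}
Let $n=224^3+27=67\cdot227\cdot739$. By Kraus's criterion \cite{Kra89} there is an integral Weierstrass equation with
$$c_4=896n,\qquad c_6=8n^2,\qquad\text{discriminant }-n^3.$$
Its $j$-invariant $-896^3$ is even and is not a singular modulus. So the curve $E$ is supersingular at $2$ and has no complex multiplication. It has type III at $67$, $227$ and $739$, all of which are $3\bmod8$ and hence inert in $\Q(i)$. Every quadratic twist of $E/\Q(i)$ has root number $-1$. By Theorem \ref{main}, $100\%$ of them have algebraic and analytic rank one. Equivalently, the rank of $E$ grows by exactly one in $100\%$ of the quadratic extensions of $\Q(i)$.
\end{example}

\appendix
\section{Degrees of parametrisations}

\begin{proposition}\label{degree}
Under Hypothesis A there is a nonzero $f:\Jac Y\to E$ satisfying \eqref{deg}.
\end{proposition}

\begin{proof}
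At an inert bad place, $\ord_2c_v(E/F)$ is $0$ for type $\mathrm I_n$, $1$ for types III and $\mathrm{III}^*$, and $2$ for type $\mathrm I_n^*$. Let $E'$ be the quadratic twist of $E$ that is ramified exactly at the inert primes of type $\mathrm I_n^*$, so that $E'$ is multiplicative at these primes. Twisting back at such a prime $p$ multiplies $(\phi,\phi)$ by $p(1-p^{-2})$, by the Rankin--Selberg formula, and divides the period $\Omega$ by $p$. The Manin constants are odd. So, up to a $2$-adic unit, the modular degree of $E$ is $\prod_p(p^2-1)$ times that of $E'$.

We start from the modular parametrisation of $E'$ and change the level in three steps. As $E[2]$ is irreducible, curves isogenous to $E'$ are isogenous to it by maps of odd degree.

\emph{Primes ramified in the quaternion algebra.} By \cite[Theorem 1]{RT97}, ramifying the algebra at two more multiplicative primes multiplies the optimal degree by $\mathcal E^2/(c_1c_2)$. Here the $c_i$ are the orders of the geometric component groups of isogenous curves at the two primes, and $\mathcal E$ divides $c_1c_2$. All these numbers are odd.

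For the other two steps, let $\tilde Y$ be the current curve with its level at $p$ replaced by full level $p$ modulo the centre. It carries an action of $G=\mathrm{PGL}_2(\F_p)$. Let $B$ be a Borel subgroup, and let $T_s$ and $T_n$ be split and non-split tori, of orders $p-1$ and $p+1$. The group $T_n$ is cyclic and acts simply transitively on $\mathbb P^1(\F_p)$.

\emph{Types III and III$^*$.} We pass from $\tilde Y/T_s$, which has level $\Gamma_0(p^2)$, to $\tilde Y/T_n$. The module $M=\Hom(\Jac\tilde Y,E')\otimes\Z_2$ is a lattice in the cuspidal representation of $G$ attached to a character of order $4$. Comparing Brauer characters identifies $M/2$ with the module of even subsets of $\mathbb P^1(\F_p)$ modulo complementation, which is absolutely irreducible. That module has a unique nonzero invariant quadratic form, namely $S\mapsto|S|/2\bmod2$. So this is the reduction of the degree form on $M$, once the latter is scaled to be primitive.

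The representation has a $T_n$-invariant line. A primitive vector on this line reduces to the class of an orbit of $T_n^2$, on which the form takes the value $(p+1)/4$. This is odd, so the vector has degree of minimal valuation in $M$. It descends to $\Jac(\tilde Y/T_n)$ up to an odd multiple, because the obstruction is a finite subgroup of $E'$ with abelian Galois action. Degrees on the two quotients are obtained from degrees on $\tilde Y$ by dividing by $p-1$ and by $p+1$. So the $2$-adic valuation of the degree drops by at least $1$.

\emph{Type $\mathrm I_n^*$.} Let $f':\Jac(\tilde Y/B)\to E'$ be the current map. For a subgroup $H\subset T_n$, let $f_H$ be the composite
$$\Jac(\tilde Y/H)\to\Jac\tilde Y\to\Jac(\tilde Y/B)\to E'.$$
The vector $f'$ generates the Steinberg representation, whose $B$-spherical function equals $-1/p$ outside $B$. Therefore
$$\deg f_H=|B|\Bigl(1-\frac{|H|-1}p\Bigr)\deg f'.$$
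This is $0$ for $H=T_n$, and $\frac12(p^2-1)\deg f'$ for $H=T_n^2$. Now $\tilde Y/T_n^2$ is the base change of $\tilde Y/T_n$ to the quadratic field of conductor $p$. So $f_{T_n^2}$ is anti-invariant, and it gives a map from $\Jac(\tilde Y/T_n)$ to the twist of $E'$ at $p$ of degree $\frac14(p^2-1)\deg f'$. Repeating this at each such prime gives a map to $E$ that satisfies \eqref{deg}.
\end{proof}

\end{document}
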